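\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks,allcolors=magenta]{hyperref}

\setenumerate{label=\rm(\alph*),leftmargin=0.35in}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\LF}{\mathcal{F}}
\newcommand{\LG}{\mathcal{G}}
\newcommand{\LH}{\mathcal{H}}
\newcommand{\LU}{\mathcal{U}}
\newcommand{\V}{\mathbf{V}}
\renewcommand{\L}{\mathbf{L}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\bb}{\mathrm{bb}}
\newcommand{\FIN}{\mathrm{FIN}}
\newcommand{\FU}{\mathrm{FU}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\restr}{\mathord{\upharpoonright}}
\newcommand{\concat}{{}^\smallfrown}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{nonumthm}{Theorem}
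\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}
\newtheorem*{ques}{Question}

\title{Full filters of block sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a filter of block sequences in a countable vector space localizes Rosendal's dichotomy for analytic sets if and only if it is full, that is, satisfies a weak pigeonhole principle. Under large cardinals, the full filters are exactly the $\L(\R)$-generic ones. Over the two-element field, our result says that every ordered-union ultrafilter is stable, which answers a question of Blass. We also show that every $(p^+)$-family is strategic, so that Smythe's local dichotomy extends to $\L(\R)$ with no added hypothesis on the family. For families which are not filters, fullness alone does not suffice, even for Borel sets.
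\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A Ramsey theorem holds \emph{locally} when the homogeneous object can be found in a family specified in advance. The classical instance is Mathias' form \cite{Mathias} of Silver's theorem for selective coideals, extended to semiselective coideals by Farah \cite{Farah}. We are concerned with block sequences in a space $E$ of countably infinite dimension over a countable field $F$. Here the result to be localized is the following exact version of Gowers' dichotomy \cite{Gowers}. (Definitions are collected in \S\ref{sec:families}.)

\begin{nonumthm}[Rosendal \cite{Rosendal}]
Given an analytic set $\A$ of block sequences, every block sequence $X$ has a block subsequence $Y$ satisfying one of the following:
\begin{enumerate}[label=\rm(\roman*)]
\item Player I can force the outcome of the asymptotic game $F[Y]$ out of $\A$.
\item Player II can force the outcome of the Gowers game $G[Y]$ into $\A$.
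\end{enumerate}
\end{nonumthm}

Let us say that a family $\LH$ of block sequences \emph{localizes} a set $\A$ if, whenever $X\in\LH$, some block subsequence $Y\in\LH$ of $X$ satisfies (i) or (ii). Smythe \cite{Smythe} introduced three conditions on families: \emph{fullness}, a weak pigeonhole principle; the \emph{$(p)$-property}, closure under diagonalization; and being \emph{strategic}, which concerns the outcomes of strategies for II. A family with the first two properties is a \emph{$(p^+)$-family}.

\begin{nonumthm}[Smythe {\cite[Theorems 1.1--1.3 and Proposition 3.6]{Smythe}}]\leavevmode
\begin{enumerate}[label=\rm(S\arabic*),leftmargin=0.45in]
\item Every $(p^+)$-family localizes all analytic sets.
\item Every family which localizes all clopen sets is full.
\item If a supercompact cardinal exists, then every strategic $(p^+)$-family localizes all sets in $\L(\R)$, and the $\L(\R)$-generic filters of block sequences are precisely the strategic $(p^+)$-filters.
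\end{enumerate}
\end{nonumthm}

For filters, the conditions studied in \cite{Smythe} form a chain:
\[
\text{strategic }(p^+)\ \Longrightarrow\ \text{strong }(p^+)\ \Longrightarrow\ (p^+)\ \Longrightarrow\ \text{full}.
\]
Whether these implications reverse was taken up in two later papers. In \cite{SmytheFilters}, Smythe showed that the first reverses when $|F|=2$, that the second reverses when $F$ is finite, and that a filter which localizes all clopen sets has the $(p)$-property. In \cite[\S8]{SmytheParam}, by an argument credited there to the referee, the first is reversed for every $F$ assuming a measurable cardinal.\footnote{The arXiv version of \cite{SmytheFilters} quotes, from a preliminary version of \cite{SmytheParam}, a consistent example of a strong $(p^+)$-filter which is not strategic. The current version of \cite{SmytheParam} instead leaves the matter open in $\ZFC$. Theorem \ref{thm:filters} excludes such an example.} The last implication was left open. Our main result reverses all three, in $\ZFC$ and over every field, so that the necessary condition in (S2) is the only hypothesis needed.

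\begin{thm}\label{thm:filters}
For a filter $\LF$ of block sequences in $E$, the following are equivalent:
\begin{enumerate}
\item $\LF$ is full.
\item $\LF$ localizes all analytic sets.
\item $\LF$ is a strategic, strong $(p^+)$-filter.
\end{enumerate}
If a supercompact cardinal exists, they are also equivalent to each of:
\begin{enumerate}[start=4]
\item $\LF$ localizes all sets in $\L(\R)$.
\item $\LF$ is $\L(\R)$-generic for the partial ordering of block sequences.
\end{enumerate}
\end{thm}

When $|F|=2$, full filters correspond to the \emph{ordered-union ultrafilters} of Blass \cite{Blass}, which contain witnesses to Hindman's theorem \cite{Hindman}, and the $(p)$-property corresponds to \emph{stability}. Whether every ordered-union ultrafilter is stable is a question of Blass from the 1980s; see \cite[Question 4.8]{KR} and \cite[\S2]{SmytheFilters}. Our proof answers it, and applies equally to the larger class of union ultrafilters \cite{BlassHindman}, whose stability was studied by Krautzberger \cite{Krautzberger}.

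\begin{thm}\label{thm:stable}
Every union ultrafilter is stable. In particular, every ordered-union ultrafilter is stable.
\end{thm}

For general families, we show that being strategic comes for free.

\begin{thm}\label{thm:strategic}
Every $(p^+)$-family is strategic. If $F$ is infinite, then every full family is strategic.
\end{thm}

Thus (S1) and the first half of (S3) hold for the same families. In fact, the $(p)$-property can be relaxed in both to one of its consequences.

\begin{thm}\label{thm:families}
Let $\LH$ be a full family such that forcing with $(\LH,\preceq^*)$ adds no reals; for instance, let $\LH$ be any $(p^+)$-family. Then $\LH$ localizes all analytic sets. If a supercompact cardinal exists, then $\LH$ localizes all sets in $\L(\R)$.
\end{thm}

In view of Theorem \ref{thm:filters}, one might expect fullness alone to be enough here. It is not:

\begin{thm}\label{thm:example}
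Over every countable field, there are a full family $\LH$ and a Borel set $\A$ such that no $Y\in\LH$ satisfies {\rm(i)} or {\rm(ii)}.
\end{thm}

The central argument is in \S\ref{sec:p}. To a decreasing sequence of block subspaces we attach a single $2$-coloring of vectors, defined by recursion, whose monochromatic subspaces come close to diagonalizing the sequence. In \S\ref{sec:analytic} we prove that $(p^+)$-families meet all suitably dense analytic sets, and deduce Theorems \ref{thm:filters} and \ref{thm:strategic}. Theorem \ref{thm:families} is proved in \S\ref{sec:LR} and Theorem \ref{thm:example} in \S\ref{sec:example}. Some questions are listed in \S\ref{sec:questions}.

Apart from (S1)--(S3), the proofs of these five theorems use only standard descriptive set theory \cite{Kechris} and, in \S\ref{sec:LR}, standard facts about forcing. The proof of Theorem \ref{thm:stable} is elementary and uses none of these.

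\section{Families of block sequences}\label{sec:families}

We follow the terminology of \cite{Smythe}. The field $F$ may be finite, $(e_n)$ is a fixed basis of $E$, and \emph{vector} means an element of $E^\times=E\setminus\{0\}$. The support $\supp(v)$ of a vector is taken with respect to $(e_n)$, and its least and greatest elements are denoted by $\min v$ and $\max v$. We write $u<v$ for $\max u<\min v$. A \emph{block sequence} is a $<$-increasing sequence of vectors. The infinite ones form a closed subspace $\bb^\infty(E)$ of $(E^\times)^\N$, where $E^\times$ is discrete. Capital letters $W,X,Y,Z$ denote infinite block sequences, with entries $w_n,x_n,y_n,z_n$.

The set of vectors in the span of $X$ is $\langle X\rangle$. We call $Y$ a \emph{block subsequence} of $X$, written $Y\preceq X$, if $\langle Y\rangle\subseteq\langle X\rangle$; in that case $\min y_n\geq\min x_n$ for all $n$. The relation $\preceq$ is closed, since whether $v\in\langle X\rangle$ depends only on the first $\max v+1$ entries of $X$. The tail $X/m$ consists of the entries of $X$ supported above $m$, so that $\langle X/m\rangle=\{v\in\langle X\rangle:\min v>m\}$. We write $Y\preceq^*X$ if $Y/m\preceq X$ for some $m$.

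A \emph{family} is a non-empty $\LH\subseteq\bb^\infty(E)$ such that $Y\in\LH$ and $Y\preceq^*X$ imply $X\in\LH$. In particular, families are closed under taking tails. We put $\LH\restr X=\{Y\in\LH:Y\preceq X\}$. A \emph{filter} is a family in which any two members have a common block subsequence belonging to the family.

\begin{defn}
Let $\LH$ be a family.
\begin{enumerate}
\item A set $\D\subseteq\bb^\infty(E)$ is \emph{$\LH$-dense below} $X\in\LH$ if each member of $\LH\restr X$ has a block subsequence in $\D$. A set $D\subseteq E^\times$ is \emph{$\LH$-dense below} $X$ if $\{Z:\langle Z\rangle\subseteq D\}$ is.
\item $\LH$ is \emph{full} if, for all $X\in\LH$ and all $D\subseteq E^\times$ which are $\LH$-dense below $X$, some $Z\in\LH\restr X$ has $\langle Z\rangle\subseteq D$.
\item $\LH$ has the \emph{$(p)$-property} if, for all $X_0\succeq X_1\succeq\cdots$ in $\LH$, some $Y\in\LH$ satisfies $Y\preceq^*X_n$ for every $n$.
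\end{enumerate}
\end{defn}

A filter $\LF$ has the \emph{strong $(p)$-property} if, given $X_{\vec x}\in\LF$ for each finite block sequence $\vec x$, there is a $Y\in\LF$ with $y_n\in\langle X_{(y_0,\ldots,y_{i-1})}\rangle$ for all $i\leq n$. A \emph{strong $(p^+)$-filter} is a full filter with this property.

In round $k$ of the \emph{Gowers game} $G[X]$, player I chooses a block subsequence $W_k\preceq X$ and player II answers with $y_k\in\langle W_k\rangle$. In round $k$ of the \emph{asymptotic game} $F[X]$, I chooses $n_k\in\N$ and II answers with $y_k\in\langle X/n_k\rangle$. In both games II must keep $y_k<y_{k+1}$, and the \emph{outcome} is $(y_k)$. A player \emph{can force} the outcome into a set if that player has a strategy all of whose outcomes lie in the set. A family $\LH$ is \emph{strategic} if, for each $X\in\LH$, every strategy for II in $G[X]$ has an outcome in $\LH$.

What we call localizing $\A$ is the case of the empty initial segment in the definition of ``$\A$ is $\LH$-strategically Ramsey'' in \cite{Smythe}. This is the only case used in the proof of (S2).

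It is well known that strategies for II can be replaced by countable objects; compare \cite{BLA} and \cite[Lemma 4.7]{Smythe}. Call a non-empty tree $T$ of finite block sequences from $\langle X\rangle$ \emph{asymptotic below} $X$ if, for all $\vec y\in T$ and $W\preceq X$, there is a $v\in\langle W\rangle$ with $\vec y\concat v\in T$. Its set of infinite branches $[T]$ is closed and contains a block subsequence of each $W\preceq X$.

\begin{lemma}\label{lem:trees}
If $\alpha$ is a strategy for II in $G[X]$, then there is a tree, asymptotic below $X$, all of whose branches are outcomes of $\alpha$. Consequently, II can force the outcome of $G[X]$ into $\A$ if and only if $[T]\subseteq\A$ for some tree $T$ asymptotic below $X$.
\end{lemma}

\begin{proof}
Build $T$ level by level, attaching to each $\vec y\in T$ a sequence $P_{\vec y}$ of moves of I to which $\alpha$ responds with $\vec y$. Start with the empty sequence. The successors of $\vec y$ are the sequences $\vec y\concat v$ such that $v=\alpha(P_{\vec y}\concat W)$ for some $W\preceq X$. For each such $v$, choose one such $W$ and let $P_{\vec y\concat v}=P_{\vec y}\concat W$. This tree is as required. Conversely, given a tree which is asymptotic below $X$, II can always move so as to stay in it.
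\end{proof}

\section{Diagonalizing with a single coloring}\label{sec:p}

In this section, fix subspaces $E=V_0\supseteq V_1\supseteq\cdots$ such that each $V_n$ is spanned by a set $B_n$ of vectors whose supports are pairwise disjoint and contained in $[n,\infty)$. The \emph{level} of a vector $v$ is
\[
\ell(v)=\max\{n:v\in V_n\}.
\]
Note that $\ell(v)\leq\min v$. The \emph{final segments} of $v=\sum_i a_ie_i$ are the vectors $\sum_{i\geq m}a_ie_i$ for $m\in\supp(v)$. Those other than $v$ are \emph{proper}.

\begin{defn}\label{def:coloring}
\begin{enumerate}
\item A \emph{record} of $v$ is a proper final segment of $v$ whose level is strictly greater than that of every longer final segment of $v$, including $v$ itself.
\item A vector $v$ is \emph{blue} if it has a red record $y$ with $\ell(y)\leq\min v$. Otherwise, $v$ is \emph{red}.
\end{enumerate}
\end{defn}

This is a recursion on the size of the support. Levels and colors are unchanged under multiplication by non-zero scalars.

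The definition is modeled on Yablo's paradox \cite{Yablo}, in which each sentence in an infinite list asserts that all later ones are false; here ``red'' plays the role of ``true''. The search for such a coloring was suggested by Zelenyuk's theorem \cite{Zelenyuk} that increasing chains of idempotents in $\beta\mathbb{Z}$ are finite, though we make no use of that result.

We need to understand the records of a sum $u+w$ with $u<w$ in two situations. In the first, $w$ has high level.

\begin{lemma}\label{lem:high}
If $\ell(w)>\max u$, then $u+w$ has the same color as $u$.
\end{lemma}

\begin{proof}
We use induction on $|\supp(u)|$. Since $\min w\geq\ell(w)$, we have $u<w$. If $t$ is a final segment of $u$, then $\ell(t)\leq\max u<\ell(w)$, and so $\ell(t+w)=\ell(t)$. A final segment of $w$ which is a record of $u+w$ has level at least $\ell(w)$, which exceeds $\min u$. Hence, the records of $u+w$ of level at most $\min(u+w)=\min u$ are exactly the vectors $t+w$, where $t$ is a record of $u$ of level at most $\min u$. For these $t$, the induction hypothesis says that $t+w$ and $t$ have the same color.
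\end{proof}

In the second situation, the level of $w$ is fixed and its support is far away. Write $u\ll w$ if $u<w$ and no $b\in B_{\ell(w)+1}$ has both $\min b\leq\max u$ and $\max b\geq\min w$. This relation depends only on $\max u$, $\ell(w)$ and $\min w$. In particular, it persists when $u$ is replaced by one of its final segments. For fixed $u$ and $k$, only finitely many $b\in B_{k+1}$ have $\min b\leq\max u$, so $u\ll w$ holds for all $w$ of level $k$ with $\min w$ large enough.

\begin{lemma}\label{lem:far}
Suppose that $u\ll w$, and let $k=\ell(w)$.
\begin{enumerate}
\item $\ell(t+w)=\min\{\ell(t),k\}$ for each final segment $t$ of $u$.
\item The records of $u+w$ of level greater than $k$ are exactly the records of $w$. Every other record of $u+w$ is either $w$, or $t+w$ for a final segment $t$ of $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $n\leq k$ we have $w\in V_n$, so $t+w\in V_n$ if and only if $t\in V_n$. Suppose that $t+w\in V_{k+1}$, and expand it in terms of $B_{k+1}$. Each $b$ which occurs has its support inside $\supp(t)\cup\supp(w)$, and hence inside one of these two sets, as $u\ll w$. Then $w\in V_{k+1}$, which is false.

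(b) By (a), the final segments of $u+w$ which are at least as long as $w$ have level at most $k$, and $w$ has level exactly $k$. So a proper final segment of $w$ is a record of $u+w$ if and only if it is a record of $w$, and in that case its level exceeds $k$.
\end{proof}

For a subspace $U$ of $E$, let $L(U)$ be the set of $k$ such that $U$ contains vectors $v$ of level $k$ with $\min v$ arbitrarily large.

\begin{prop}\label{prop:key}
If all vectors in a subspace $U$ have the same color, then $L(U)$ is finite.
\end{prop}

\begin{proof}
Suppose first that the color is red. We show that $L(U)$ has at most one element. If $j<k$ are in $L(U)$, choose $u\in U$ of level $j$ with $\min u\geq k$, and then $w\in U$ of level $k$ with $u\ll w$. By Lemma \ref{lem:far}(a), $v=u+w$ has level $j$. Let $y$ be the longest final segment of $v$ lying in $V_k$. Then $y$ is a record of $v$, it is at least as long as $w$, and $\ell(y)=k\leq\min v$. As $v$ is red, $y$ must be blue. So $y$ has a red record $y'$ with
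\[
\ell(y')\leq\min y\leq\min w.
\]
Either $y=w$, or $y=t+w$ with $t\ll w$. Since $\ell(y')>k$, in either case $y'$ is a record of $w$, by Lemma \ref{lem:far}(b). Thus $w$ is blue, a contradiction.

Now suppose that the color is blue. For each $k\in L(U)$, fix $a_k\in U$ of level $k$ and put $m_k=\min a_k$, so that $m_k\geq k$.

\begin{claim}
If $k\in L(U)$, $w\in U$ has level $k$, and $a_k\ll w$, then $w$ has a red record of level at most $m_k$.
\end{claim}

Indeed, $a_k+w$ is blue, so it has a red record of level at most $m_k$. By Lemma \ref{lem:far}(a), $a_k+w$ has level $k$. This record therefore has level greater than $k$, and is a record of $w$ by Lemma \ref{lem:far}(b). This proves the claim.

If $L(U)$ is infinite, there are $j,k\in L(U)$ with $k>m_j$. Choose $u\in U$ of level $j$ with $a_j\ll u$ and $\min u\geq m_k$. Then choose $w\in U$ of level $k$ with $a_k\ll w$ and $u\ll w$. The vector $v=u+w$ has the same level and the same minimum as $u$, so $a_j\ll v$. By the claim, $v$ has a red record $y$ with $\ell(y)\leq m_j<k$. By Lemma \ref{lem:far}(b), $y=t+w$ for a final segment $t$ of $u$. By the claim again, $w$ has a red record $y'$ with
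\[
\ell(y')\leq m_k\leq\min u\leq\min y.
\]
Since $t\ll w$, Lemma \ref{lem:far}(b) shows that $y'$ is a record of $y$. Thus $y$ is blue, a contradiction.
\end{proof}

\begin{thm}\label{thm:p}
Every full filter has the $(p)$-property.
\end{thm}

\begin{proof}
Let $\LF$ be a full filter and let $X_0\succeq X_1\succeq\cdots$ be in $\LF$. Let $V_0=E$, let $V_{n+1}$ be the span of $X_n/n$, and color the vectors as in Definition \ref{def:coloring}.

We first check that every $Y\in\LF$ has a block subsequence $W$ with $\langle W\rangle$ monochromatic. As $\LF$ is a filter, $\langle Y\rangle$ meets each $V_n$. So we can choose $w_i\in\langle Y\rangle$ with $\ell(w_{i+1})>\max w_i$ for all $i$. These form a block sequence, and after passing to a subsequence they all have the same color. A vector in $\langle W\rangle$ has the form $\lambda w_i+w$, where $\lambda\neq0$ and either $w=0$ or $\ell(w)>\max w_i$. By Lemma \ref{lem:high}, it has the color of $w_i$.

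It follows that either the red vectors are $\LF$-dense below $(e_n)$, or some $X\in\LF$ has no block subsequence with red span, in which case the blue vectors are $\LF$-dense below $X$. In both cases, fullness yields a $Z\in\LF$ with $\langle Z\rangle$ monochromatic. Let $U$ be the span of $Z$. By Proposition \ref{prop:key}, there is an $N$ greater than all elements of $L(U)$. Take $Y\in\LF$ with $\langle Y\rangle\subseteq U\cap V_N$. No entry of $Y$ has level less than $N$. For $k\geq N$, only finitely many entries have level $k$, because $k\notin L(U)$. So $\ell(y_i)\to\infty$, which means that $Y\preceq^*X_n$ for all $n$.
\end{proof}

Let $\FIN$ be the set of non-empty finite subsets of $\N$. For an infinite set $B\subseteq\FIN$ of pairwise disjoint sets, let $\FU(B)$ be the set of non-empty finite unions of members of $B$. An ultrafilter $\LU$ on $\FIN$ is a \emph{union ultrafilter} if it has a base of sets of the form $\FU(B)$, and an \emph{ordered-union ultrafilter} if each such $B$ can be taken to be a block sequence. It is \emph{stable} if, whenever $\FU(A_n)\in\LU$ for all $n\in\N$, there is a set $\FU(C)$ in this base such that $C\setminus\FU(A_n)$ is finite for every $n$.

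\begin{proof}[Proof of Theorem \ref{thm:stable}]
Take $|F|=2$ and identify vectors with their supports, so that $\FU(B)\cup\{\emptyset\}$ is the span of $B$. Let $\LU$ be a union ultrafilter and let $\FU(A_n)\in\LU$ for all $n$. The set $\{v:\min v\leq n\}$ contains no set of the form $\FU(B)$, so its complement is in $\LU$. Hence, starting with $B_0=\{\{i\}:i\in\N\}$, we can choose $\FU(B_{n+1})\in\LU$ with
\[
\FU(B_{n+1})\subseteq\FU(B_n)\cap\FU(A_n)\cap\{v:\min v>n\}.
\]
Let $V_n$ be the span of $B_n$, and color $\FIN$ as in Definition \ref{def:coloring}. Some $\FU(B)\in\LU$ is monochromatic. By Proposition \ref{prop:key}, applied to the span $U$ of $B$, there is an $N$ greater than all elements of $L(U)$. Take $\FU(C)$ in the base of $\LU$ with $\FU(C)\subseteq\FU(B)\cap\FU(B_N)$. As in the preceding proof, each level is taken by only finitely many members of $C$. Thus $C\setminus\FU(A_n)$ is finite for all $n$.
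\end{proof}

Blass \cite[Theorem 4.2]{Blass} proved that stable ordered-union ultrafilters contain homogeneous sets for analytic partitions of the infinite block sequences in $\FIN$. This is now seen to be true of all ordered-union ultrafilters. Likewise, Raghavan and Stepr\=ans \cite{RS} constructed a model with $2^{\aleph_0}$ non-isomorphic selective ultrafilters and no stable ordered-union ultrafilters. By Theorem \ref{thm:stable}, their model has no ordered-union ultrafilters at all.

\section{Meeting analytic sets}\label{sec:analytic}

The aim of this section is the following theorem, which by (S1) applies to every $(p^+)$-family.

\begin{thm}\label{thm:meet}
Let $\LH$ be a full family, and assume that either $F$ is infinite or $\LH$ localizes all open sets. If $\D\subseteq\bb^\infty(E)$ is analytic and $\LH$-dense below $X\in\LH$, then $\D$ meets $\LH\restr X$.
\end{thm}

Call a subset of $\bb^\infty(E)$ \emph{hereditary} if it is closed under taking block subsequences. We begin by reducing to closed hereditary sets. The next lemma is an analogue of the theorem of Greb\'ik and Vidny\'anszky \cite{GV} that every tall analytic ideal contains a closed tall set.

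\begin{lemma}\label{lem:closed}
For every analytic $\D\subseteq\bb^\infty(E)$, there is a closed hereditary set $\C$ such that each member of $\C$ is a block subsequence of a member of $\D$, and each member of $\D$ has a block subsequence in $\C$.
\end{lemma}

\begin{proof}
We may assume that $\D$ is the range of a continuous map $f$ on $\N^\N$. Let
\[
\C=\{Y:\exists a\in\N^\N\,(Y\preceq f(a)\text{ and }\forall n\ a(n)\leq\min y_n)\}.
\]
This set is hereditary, since passing to a block subsequence does not decrease $\min y_n$. It contains every sufficiently sparse subsequence of each $f(a)$. To see that it is closed, let $Y^i\to Y$, where $a^i$ witnesses $Y^i\in\C$. For each $n$, we have $a^i(n)\leq\min y_n$ for all large $i$. So a subsequence of $(a^i)$ converges to some $a$ with $a(n)\leq\min y_n$ for all $n$. Since $f$ is continuous and $\preceq$ is closed, $Y\preceq f(a)$.
\end{proof}

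Over an infinite field, the ratios between coefficients allow a single vector to encode a finite block sequence.

\begin{lemma}\label{lem:infinite}
Suppose that $F$ is infinite and $\LH$ is full. If $\C$ is closed, hereditary, and $\LH$-dense below $X\in\LH$, then $\C$ meets $\LH\restr X$.
\end{lemma}

\begin{proof}
Fix a bijection $h:F\setminus\{0\}\to\N$. Let $v=\sum_{i\leq r}a_ie_{n_i}$, where $n_0<\cdots<n_r$ and each $a_i\neq0$. The pairs $(n_i,n_{i+1})$ are the \emph{joints} of $v$, and the \emph{height} of such a joint is $h(a_{i+1}/a_i)$. A joint is \emph{exposed} if its height exceeds every height which occurs at two different joints of $v$. Cutting $v$ at its exposed joints produces a finite block sequence $\pi(v)$ whose sum is $v$. Say that $v$ is \emph{sealed} if it has no exposed joints.

Given $u_0<\cdots<u_k$, we can choose non-zero scalars $\lambda_i$, one after another, so that the $k$ joints of $v=\sum_i\lambda_iu_i$ lying between successive $u_i$'s have any prescribed heights. The remaining joints keep the heights they had in the $u_i$'s. Choose the new heights greater than all of the old ones. There are two cases of interest.
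\begin{enumerate}[label=\rm(\arabic*)]
\item If $k=2$ and the two new heights are equal, then $v$ is sealed. Hence, every block sequence has a block subsequence consisting of sealed vectors.
\item If the new heights are distinct, then all of the new joints are exposed. Hence, each $u_i$ is in the span of $\pi(v)$.
\end{enumerate}

Let $D$ be the set of vectors $v$ such that, for some $W\in\C$, all entries of $\pi(v)$ lie in $\langle W\rangle$. We claim that $D$ is $\LH$-dense below $X$. Given $Y\in\LH\restr X$, there is a $W\preceq Y$ in $\C$. By (1), and as $\C$ is hereditary, we may assume that its entries are sealed. Let $v\in\langle W\rangle$, and let $w_i$ occur in the expansion of $v$. The height of any joint of $w_i$ is at most a height which occurs twice in $w_i$, and thus twice in $v$. So no joint of $w_i$ is exposed in $v$. This shows that $v$ is cut only between entries of $W$, so the entries of $\pi(v)$ lie in $\langle W\rangle$. Thus $\langle W\rangle\subseteq D$, proving the claim.

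By fullness, there is a $Z\in\LH\restr X$ with $\langle Z\rangle\subseteq D$. For each $k$, apply (2) to $z_0,\ldots,z_k$ to find a $W\in\C$ with $z_0,\ldots,z_k\in\langle W\rangle$. Then $(z_0,\ldots,z_k)\concat(W/\max z_k)$ is a block subsequence of $W$, and so belongs to $\C$. As $\C$ is closed, $Z\in\C$.
\end{proof}

Over a finite field, we instead count gaps modulo $2$, a device familiar from the theory of union ultrafilters \cite{Blass}, \cite{BlassHindman}. For $(p^+)$-filters, the next lemma can also be extracted from \cite[\S4]{SmytheFilters} together with \cite[\S4]{Smythe}.

\begin{lemma}\label{lem:finite}
Suppose that $F$ is finite, and that $\LH$ is full and localizes all open sets. If $\C$ is closed, hereditary, and $\LH$-dense below $X\in\LH$, then $\C$ meets $\LH\restr X$.
\end{lemma}

\begin{proof}
Take $Y\in\LH\restr X$ satisfying (i) or (ii) for the complement of $\C$. In $G[Y]$, player I can force the outcome into $\C$ by playing a fixed $W\preceq Y$ from $\C$ in every round. So (ii) fails, and I has a strategy $\sigma$ in $F[Y]$ whose outcomes all lie in $\C$. We regard $\sigma$ as a function of II's previous moves. Since $F$ is finite, there is a $g:\N\to\N$ such that $\sigma(\vec y)\leq g(m)$ whenever $\vec y$ is a legal sequence of moves supported in $[0,m]$.

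For a vector $v$, let $c(v)$ be one more than the number of pairs $m<m'$ of consecutive elements of $\supp(v)$ with $m'>g(m)$. For $u<v$,
\begin{equation}\label{eq:gaps}
c(u+v)=\begin{cases}c(u)+c(v)&\text{if }\min v>g(\max u),\\ c(u)+c(v)-1&\text{otherwise.}\end{cases}
\end{equation}
Every block sequence has a subsequence $(u_i)$ such that $\min u_{i+1}>g(\max u_i)$ for all $i$ and the parity of $c(u_i)$ is constant. By \eqref{eq:gaps}, $c$ is even on all vectors in the span of $(u_{2i}+u_{2i+1})_i$. Fullness therefore gives a $Z\in\LH$ with $Z\preceq Y/\sigma(\emptyset)$ such that $c$ is even on $\langle Z\rangle$. Applying \eqref{eq:gaps} to $z_n+z_{n+1}$, we see that $\min z_{n+1}>g(\max z_n)$ for all $n$. By induction, $z_0,z_1,\ldots$ are legal moves against $\sigma$, and so $Z\in\C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:meet}]
We may assume that every member of $\D$ is a block subsequence of $X$. The set $\C$ given by Lemma \ref{lem:closed} is $\LH$-dense below $X$. By Lemma \ref{lem:infinite} or Lemma \ref{lem:finite}, it contains some $Y\in\LH$. Take $W\in\D$ with $Y\preceq W$. Since families are closed upwards, $W\in\LH\restr X$.
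\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strategic}]
In both cases, Theorem \ref{thm:meet} applies to the family $\LH$ in question. Let $\alpha$ be a strategy for II in $G[X]$, where $X\in\LH$, and let $T$ be the tree given by Lemma \ref{lem:trees}. The set $[T]$ is closed and $\LH$-dense below $X$. So it contains a member of $\LH$, and this member is an outcome of $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:filters}]
Assume (a). By Theorem \ref{thm:p}, $\LF$ is a $(p^+)$-filter, and by Theorem \ref{thm:strategic} it is strategic. For the strong $(p)$-property, let $X_{\vec x}\in\LF$ be given for each finite block sequence $\vec x$. The set
\[
\D=\{Y:y_n\in\langle X_{(y_0,\ldots,y_{i-1})}\rangle\text{ for all }i\leq n\}
\]
is closed. Since finitely many members of $\LF$ always have a common block subsequence, a member of $\D$ can be built, entry by entry, below any member of $\LF$. By Theorem \ref{thm:meet}, $\D$ meets $\LF$. This proves (c).

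Next, (c) implies (b) by (S1), and (b) implies (a) by (S2). If a supercompact cardinal exists, then (c) implies both (d) and (e) by (S3). Finally, (d) implies (b), and (e) implies (a) by (S3).
\end{proof}

\section{Families and $\L(\R)$}\label{sec:LR}

For $(p^+)$-families, the conclusion of Theorem \ref{thm:families} is immediate from (S1), (S3) and Theorem \ref{thm:strategic}. For the general statement, we pass to a generic filter, as in \cite[\S7]{Smythe}. By Theorem \ref{thm:filters}, the only property of that filter we need to check is fullness. Note that the $(p)$-property makes $(\LH,\preceq^*)$ $\sigma$-closed, so that it adds no reals.

\begin{proof}[Proof of Theorem \ref{thm:families}]
Let $\A$ be analytic, or let $\A\in\L(\R)$ and assume that there is a supercompact cardinal. Given $X\in\LH$, let $\LG$ be $\V$-generic for $(\LH,\preceq^*)$ with $X\in\LG$. The models $\V$ and $\V[\LG]$ have the same block sequences, the same subsets of $E$, and the same $\L(\R)$. A supercompact cardinal remains supercompact in $\V[\LG]$, as the forcing has size at most $2^{\aleph_0}$ \cite{LevySolovay}. Since $\LG$ is closed under taking tails, it is a filter in the sense of \S\ref{sec:families}.

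We claim that $\LG$ is full in $\V[\LG]$. Suppose that $D\subseteq E^\times$ is $\LG$-dense below $X'\in\LG$. We have $D\in\V$, and fullness of $\LH$ says that
\[
\{Y\in\LH:\langle Y\rangle\subseteq D,\text{ or no }Z\preceq Y\text{ has }\langle Z\rangle\subseteq D\}
\]
is dense in $\LH$. So $\LG$ contains some $Y$ from this set. Both alternatives pass to block subsequences, so we may take $Y\preceq X'$. The second alternative is then impossible, which proves the claim.

By Theorem \ref{thm:filters}, applied in $\V[\LG]$, some $Y\in\LG\restr X$ satisfies (i) or (ii) there. A strategy for I in $F[Y]$ is coded by a real. By Lemma \ref{lem:trees}, (ii) is likewise equivalent to a statement about $\A$ whose quantifiers range over reals. Hence $Y$ satisfies (i) or (ii) in $\V$, and $Y\in\LH\restr X$.
\end{proof}

Our results also remove a hypothesis from the two main theorems of \cite{SmytheParam}. The perfect-set parametrization of (S1) is proved there for strategic $(p^+)$-families, and so holds for all $(p^+)$-families. It is also proved there that a strategic $(p^+)$-filter generates a strong $(p^+)$-filter after Sacks forcing. By Theorem \ref{thm:filters}, this says simply that Sacks forcing preserves full filters.

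\section{A full family which fails the dichotomy}\label{sec:example}

We prove Theorem \ref{thm:example}. The family will be generated by a tree of height $\omega$, each step of which takes care of one instance of fullness. The Borel set will consist, roughly, of the block sequences which follow an infinite branch of that tree.

Fix a bijection $\#:E^\times\to\N$. It induces a lexicographic order on $\bb^\infty(E)$, in which every non-empty closed set has a least element. It also identifies the subsets of $E^\times$ with the points of $2^\N$. Enumerate the finite binary strings in order of length, and for $D\subseteq E^\times$ let $I_D\subseteq\N$ be the set of indices of the initial segments of $D$. Let $X^D$ be the subsequence $(x_n)_{n\in I_D}$ of $X$. The map $(X,D)\mapsto X^D$ is continuous. Since $I_D\cap I_{D'}$ is finite for $D\neq D'$,
\begin{equation}\label{eq:ad}
Z\preceq^*X^D\text{ and }Z\preceq^*X^{D'}\quad\Longrightarrow\quad D=D'.
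\end{equation}
Put
\[
S(X,D)=\{W\preceq X^D:\langle W\rangle\subseteq D\}.
\]
The relation $W\in S(X,D)$ is closed. Let $N(X,D)$ be the least element of $S(X,D)$ if this set is non-empty, and $X^D$ otherwise. For finite sequences $s$ of subsets of $E^\times$, define $X_s$ by
\[
X_\emptyset=(e_n),\qquad X_{s\concat D}=N(X_s,D),
\]
and let $\LH$ be the family $\{Y:X_s\preceq^*Y\text{ for some }s\}$.

\begin{lemma}
$\LH$ is full.
\end{lemma}

\begin{proof}
Let $D$ be $\LH$-dense below $X\in\LH$, and choose $s$ and $m$ with $X_s/m\preceq X$. As $X_{s\concat D}\preceq X_s^D$, we have $X_s^D/m\in\LH\restr X$. So $S(X_s,D)\neq\emptyset$, and $\langle X_{s\concat D}\rangle\subseteq D$. Then $X_{s\concat D}/m$ is the required member of $\LH\restr X$.
\end{proof}

We do not claim that $N$ is Borel. However, it can be computed in a Borel way from any sufficiently sparse block sequence. Say that $Z$ \emph{dominates} $W$ if $\#w_n\leq\min z_n$ for all but finitely many $n$. If $Z$ dominates no element of $S(X,D)$, let $N_Z(X,D)=X^D$. Otherwise, let $N_Z(X,D)$ be the least element of $S(X,D)$ dominated by $Z$, leaving it undefined if there is no least one. Whenever it is defined, $N_Z(X,D)\preceq X^D$. Moreover,
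\begin{equation}\label{eq:dom}
Z\text{ dominates }N(X,D)\quad\Longrightarrow\quad N_Z(X,D)=N(X,D).
\end{equation}
Let $\A$ be the set of all $Z$ for which there are sequences $(D_k)$ and $(W_k)$ such that
\begin{equation}\label{eq:A}
W_0=(e_n),\qquad W_{k+1}=N_Z(W_k,D_k),\qquad Z\preceq^*W_k\qquad(k\in\N).
\end{equation}

\begin{lemma}
$\A$ is Borel.
\end{lemma}

\begin{proof}
For a finite block sequence $\vec w$ and $m\in\N$, let $P_{\vec w,m}$ be the set of triples $(X,D,Z)$ for which some $W\in S(X,D)$ extends $\vec w$ and satisfies $\#w_n\leq\max\{m,\min z_n\}$ for all $n$. This set is closed, by the compactness argument of Lemma \ref{lem:closed}. Now, $W=N_Z(X,D)$ if and only if one of the following holds:
\begin{enumerate}[label=\rm(\arabic*)]
\item $W=X^D$, and $(X,D,Z)\notin P_{\emptyset,m}$ for all $m$.
\item $W\in S(X,D)$, $Z$ dominates $W$, and $(X,D,Z)\notin P_{\vec w,m}$ for all $m$ and all $\vec w$ which lexicographically precede the initial segment of $W$ of the same length.
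\end{enumerate}
So \eqref{eq:A} is a Borel condition on $(Z,(D_k),(W_k))$. For a given $Z$, it has at most one solution. Indeed, once $W_k$ is known, $D_k$ is determined by \eqref{eq:ad}, because $Z\preceq^*W_{k+1}\preceq W_k^{D_k}$, and this determines $W_{k+1}$. Thus $\A$ is an injective continuous image of a Borel set, and is Borel by the Lusin--Souslin theorem \cite[Theorem 15.1]{Kechris}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Let $Y\in\LH$, and fix $s$ and $m$ with $X_s/m\preceq Y$.

To refute (i), we show that II can force the outcome of $F[Y]$ into $\A$. Extend $s$ to an infinite sequence $b$ of subsets of $E^\times$. In round $n$, II plays a vector $z_n\in\langle X_{b\restr(|s|+n)}/m\rangle$. This is chosen with $\min z_n$ so large that the move is legal, and that $\min z_n\geq\#x$ whenever $x$ is the $n$th entry of $X_{b\restr k}$ for some $k\leq n$. For every $k$, the outcome $Z$ dominates $X_{b\restr k}$ and satisfies $Z\preceq^*X_{b\restr k}$. By \eqref{eq:dom}, the sequences $D_k=b(k)$ and $W_k=X_{b\restr k}$ satisfy \eqref{eq:A}. So $Z\in\A$.

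To refute (ii), we show that I can force the outcome of $G[Y]$ out of $\A$. Fix distinct $D,D'\subseteq E^\times$. In round $n$, I plays a tail of $X_s^D$ if $n$ is even, and a tail of $X_s^{D'}$ if $n$ is odd. The tail is chosen with supports above $m$, and above $\#x$ whenever $x$ is the $n$th entry of $X_{s\restr k}$ for some $k\leq|s|$. The outcome $Z$ is then a block subsequence of $X_s$ which dominates $X_{s\restr k}$ for all $k\leq|s|$.

Suppose that $(D_k)$ and $(W_k)$ satisfy \eqref{eq:A} for this $Z$. We show by induction that $W_k=X_{s\restr k}$ for $k\leq|s|$. If this holds for some $k<|s|$, then $Z\preceq^*W_k^{D_k}$ and $Z\preceq X_{s\restr(k+1)}\preceq W_k^{s(k)}$. So $D_k=s(k)$ by \eqref{eq:ad}, and $W_{k+1}=X_{s\restr(k+1)}$ by \eqref{eq:dom}. It follows that $Z\preceq^*X_s^{D_{|s|}}$. Applying \eqref{eq:ad} to the even entries of $Z$ gives $D_{|s|}=D$, while the odd entries give $D_{|s|}=D'$. This contradiction shows that $Z\notin\A$.
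\end{proof}

When $F$ is infinite, this family is strategic by Theorem \ref{thm:strategic}. So being full and strategic does not imply localizing all Borel sets either.

\section{Further questions}\label{sec:questions}

Theorem \ref{thm:filters} characterizes the filters which localize Rosendal's dichotomy. For families, Theorems \ref{thm:families} and \ref{thm:example} show that one condition added to fullness is enough and that some condition is needed, but we have no exact characterization. Two concrete points remain. The first is whether the assumption on the field in Theorem \ref{thm:strategic} matters.

\begin{ques}
Is every full family over a finite field strategic?
\end{ques}

The second concerns the complexity of the set in Theorem \ref{thm:example}.

\begin{ques}
Over an infinite field, does every full family localize all open sets?
\end{ques}

Finally, our colorings depend on exact supports and coefficients, and are destroyed by small perturbations. They therefore do not apply to the approximate notion of fullness used for normed spaces in \cite[\S8]{Smythe}.

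\begin{ques}
Does every almost full filter of normalized block sequences have the $(p)$-property?
\end{ques}

\begin{thebibliography}{99}

\bibitem{BLA}
J.~Bagaria and J.~L\'opez-Abad.
\newblock Weakly Ramsey sets in Banach spaces.
\newblock {\em Adv. Math.}, 160(2):133--174, 2001.

\bibitem{Blass}
A.~Blass.
\newblock Ultrafilters related to Hindman's finite-unions theorem and its extensions.
\newblock In {\em Logic and combinatorics}, volume 65 of {\em Contemp. Math.}, pages 89--124. Amer. Math. Soc., 1987.

\bibitem{BlassHindman}
A.~Blass and N.~Hindman.
\newblock On strongly summable ultrafilters and union ultrafilters.
\newblock {\em Trans. Amer. Math. Soc.}, 304(1):83--97, 1987.

\bibitem{Farah}
I.~Farah.
\newblock Semiselective coideals.
\newblock {\em Mathematika}, 45(1):79--103, 1998.

\bibitem{Gowers}
W.~T. Gowers.
\newblock An infinite Ramsey theorem and some Banach-space dichotomies.
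\newblock {\em Ann. of Math. (2)}, 156(3):797--833, 2002.

\bibitem{GV}
J.~Greb\'ik and Z.~Vidny\'anszky.
\newblock Tall $F_\sigma$ subideals of tall analytic ideals.
\newblock arXiv:2009.13686.

\bibitem{Hindman}
N.~Hindman.
\newblock Finite sums from sequences within cells of a partition of $\N$.
\newblock {\em J. Combinatorial Theory Ser. A}, 17:1--11, 1974.

\bibitem{Kechris}
A.~S. Kechris.
\newblock {\em Classical descriptive set theory}, volume 156 of {\em Graduate Texts in Mathematics}.
\newblock Springer-Verlag, 1995.

\bibitem{Krautzberger}
P.~Krautzberger.
\newblock On union ultrafilters.
\newblock {\em Order}, 29:317--343, 2012.

\bibitem{KR}
B.~Kuzeljevi\'c and D.~Raghavan.
\newblock Order structure of P-point ultrafilters and their relatives.
\newblock arXiv:2404.03238.

\bibitem{LevySolovay}
A.~L\'evy and R.~M. Solovay.
\newblock Measurable cardinals and the continuum hypothesis.
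\newblock {\em Israel J. Math.}, 5:234--248, 1967.

\bibitem{Mathias}
A.~R.~D. Mathias.
\newblock Happy families.
\newblock {\em Ann. Math. Logic}, 12(1):59--111, 1977.

\bibitem{RS}
D.~Raghavan and J.~Stepr\=ans.
\newblock Stable ordered-union versus selective ultrafilters.
\newblock arXiv:2302.05539.

\bibitem{Rosendal}
C.~Rosendal.
\newblock An exact Ramsey principle for block sequences.
\newblock {\em Collect. Math.}, 61(1):25--36, 2010.

\bibitem{Smythe}
I.~B. Smythe.
\newblock A local Ramsey theory for block sequences.
\newblock {\em Trans. Amer. Math. Soc.}, 370(12):8859--8893, 2018. arXiv:1609.09016.

\bibitem{SmytheFilters}
I.~B. Smythe.
\newblock Filters on a countable vector space.
\newblock {\em Fund. Math.}, 260, 2023. arXiv:2101.06501.

\bibitem{SmytheParam}
I.~B. Smythe.
\newblock Parametrizing the Ramsey theory of vector spaces I: Discrete spaces.
\newblock arXiv:2108.00544.

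\bibitem{Yablo}
S.~Yablo.
\newblock Paradox without self-reference.
\newblock {\em Analysis}, 53(4):251--252, 1993.

\bibitem{Zelenyuk}
Y.~Zelenyuk.
\newblock Increasing sequences of principal left ideals of $\beta\mathbb{Z}$ are finite.
\newblock {\em Fund. Math.}, 258, 2022.

\end{thebibliography}

\end{document}
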